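\documentclass[12pt]{article}
\usepackage[margin=1.95cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,times}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\renewcommand{\thelemma}{S\arabic{lemma}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\maj}{\operatorname{maj}}
\newcommand{\logit}{\operatorname{logit}}

\begin{document}
\title{\bf Higher-Order De-biased Lasso for Generalized Linear Models with Proportionally Many Covariates: The Exact Range of Sparsity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Joint analyses of genetic variants often use generalized linear models in which the number of covariates $p$ is a sizeable fraction of the sample size $n$. Xia, Nan and Li (2021) de-biased the lasso with the inverse sample Hessian. They proved asymptotic normality of linear combinations when $p^2/n\to0$ and $s_0\log(p)(p/n)^{1/2}\to0$, where $s_0$ is the number of non-zero coefficients. We add leave-out corrections to their estimator and obtain root-$n$ normal inference for every linear combination when $p$ is proportional to $n$ and $s_0\le n^{1-\epsilon}$, for any $\epsilon>0$. The covariate distribution is unknown, and the one added requirement is a well-conditioned sample Gram matrix. This range of sparsity cannot be enlarged. For logistic regression with $p/n\to\kappa\in(0,1)$, a coefficient can be estimated uniformly at the root-$n$ rate under these assumptions if and only if $\limsup\log s_0/\log n<1$. We also show that the original estimator remains valid for proportional $p$ when $s_0\log p=o(n^{1/2})$, and can fail when $s_0\log p\asymp n^{1/2}$.\\[0.1cm]

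\noindent\textbf{Keywords:} bias correction, leave-out estimation, logistic regression, minimax lower bound, proportional asymptotics
\end{abstract}

\section{Introduction}

A study that models a disease outcome jointly on the variants in several genes may have a hundred covariates and only a few hundred subjects. In the lung cancer analysis of Xia, Nan and Li (2021), one stratum has 107 predictors and 297 subjects. Maximum likelihood is badly biased at such ratios (Sur and Cand\`es, 2019). Xia et al.\ therefore took one Newton step from the lasso, using the inverse of the sample Hessian. Their simulations support this \emph{refined} de-biased lasso when $p/n$ is not small. Their Theorem 1, however, needs
\begin{equation}\label{eq:old}
p^2/n\to0\qquad\text{and}\qquad s_0\log(p)(p/n)^{1/2}\to0.
\end{equation}

One line of work on generalized linear models (GLMs) allows much larger $p$ by assuming strong sparsity. It builds on Zhang and Zhang (2014), van de Geer et al.\ (2014) and Javanmard and Montanari (2014). Guo et al.\ (2021) and Cai et al.\ (2023) treat binary outcomes without a sparse inverse information matrix, and Liang and Tan (2025) treat dense loadings under misspecification. All of these need $s_0$ to be below $n^{1/2}$. Such a restriction is necessary when $p$ is much larger than $n$ (Cai and Guo, 2017).

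A second line drops sparsity and limits $p$. The jackknife reaches $p$ of order $n^{2/3}$, up to logarithms (Lin et al., 2024). Higher-order corrections go further for bilinear forms and linear projection parameters, with $p=o(n)$ (Liu and Li, 2023; Liu et al., 2026; Chang and Kuchibhotla, 2026). A third line takes $p\asymp n$ and relies on Gaussian covariates or on universality conditions (Sur and Cand\`es, 2019; Chen et al., 2024). To our knowledge, it was not known whether root-$n$ inference in GLMs is possible when $p\asymp n$, $s_0\gg n^{1/2}$ and the covariate distribution is unknown.

We show that it is possible for $s_0\le n^{1-\epsilon}$, and in general impossible for $s_0=n^{1-o(1)}$. The impossibility is caused by the nonlinearity of the model. In a linear model, least squares has the root-$n$ rate on every well-conditioned design, and the lower bound of Lu (2026) concerns $p>n$.

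Section 2 constructs the estimator and Section 3 states the results. Section 4 discusses their scope and the origins of the techniques. Proofs are in Appendix A.

\section{Method}

\subsection{Background and set-up}

We write $\|\cdot\|_q$ for vector norms, $\|\cdot\|$ for the spectral norm and $\|\cdot\|_{\psi_2}$ for the sub-Gaussian norm of a random variable or vector. The data $(y_i,x_i)$, $i\le n$, are independent copies of $(y,x)$. Here $x=(1,\widetilde x^T)^T\in\mathbb R^d$, $d=p+1$ and $p\to\infty$. The matrix $X$ has rows $x_i^T$. The negative log-likelihood is
\[
\rho_\xi(y,x)=-yx^T\xi+b(x^T\xi),\qquad \xi=(\beta_0,\beta^T)^T.
\]
The true value $\xi^0$ has at most $s_0\ge1$ non-zero entries. The inverse information matrix is $\Theta_{\xi^0}=[E\{b''(x^T\xi^0)xx^T\}]^{-1}$.

The lasso based on the first $\ell$ observations minimizes
\begin{equation}\label{eq:lasso}
\ell^{-1}\sum_{i\le\ell}\rho_\xi(y_i,x_i)+\lambda\|\beta\|_1,\qquad \lambda=c_\lambda\{\log(p)/\ell\}^{1/2},
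\end{equation}
where $c_\lambda$ is a sufficiently large constant. Let $\widehat\xi$ be the lasso with $\ell=n$. The estimator of Xia et al.\ (2021) is
\begin{equation}\label{eq:ref}
\widehat b=\widehat\xi+\widehat\Theta\,\frac1n\sum_{i\le n}x_i\{y_i-b'(x_i^T\widehat\xi)\},\qquad
\widehat\Theta=\Big\{\frac1n\sum_{i\le n}b''(x_i^T\widehat\xi)x_ix_i^T\Big\}^{-1}.
\end{equation}

\subsection{Higher-order de-biased lasso}

Let $\widetilde\xi$ be the lasso based on the first $\ell=o(n)$ observations, and let $h=\xi^0-\widetilde\xi$. Indices in this subsection range over the other observations. Put $a_i=x_i^T\widetilde\xi$ and
\[
w_i=b''(a_i),\qquad u_i=y_i-b'(a_i),\qquad
\phi_i(t)=\frac{w_it}{b'(a_i+t)-b'(a_i)},\qquad H_S=\sum_{i\notin S}w_ix_ix_i^T,
\]
with $\phi_i(0)=1$. The conditional mean $m_i=E(u_i\mid x_i,\widetilde\xi)$ satisfies $w_ix_i^Th=m_i\phi_i(x_i^Th)$. Hence, whenever $H_S$ is invertible,
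\begin{equation}\label{eq:key}
h=\sum_{j\notin S}H_S^{-1}x_j\,m_j\,\phi_j(x_j^Th).
\end{equation}
The Newton step takes $S=\emptyset$ and replaces $m_j$ by $u_j$ and $\phi_j$ by 1. We instead substitute \eqref{eq:key} into itself, each time leaving out the observations already used. Only products of \emph{distinct} $m_j$ then occur, and these have unbiased estimators even when $y$ is binary.

Fix $\alpha\in\mathbb R^d$. For tuples $\bi$ of distinct indices, define functions of $z\in\mathbb R^d$ by
\begin{equation}\label{eq:rec}
F_\emptyset(z)=\alpha^Tz,\qquad
F_{(\bi,j)}(z)=\phi_j(x_j^Tz)\,x_j^TH_{\bi}^{-1}\int_0^1(\nabla F_{\bi})(tz)\,dt\quad(j\notin\bi).
\end{equation}
By \eqref{eq:key}, $F_\bi(h)=F_\bi(0)+\sum_{j\notin\bi}m_jF_{(\bi,j)}(h)$. Write $m_\bi=\prod_{i\in\bi}m_i$, and likewise for other letters. Iteration gives the exact identity
\begin{equation}\label{eq:exact}
\alpha^Th=\sum_{1\le|\bi|\le J}F_\bi(0)m_\bi+\sum_{|\bi|=J+1}F_\bi(h)m_\bi.
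\end{equation}
The numbers $F_\bi(0)$ are observable and linear in $\alpha$. For a set $S$, define $c_S\in\mathbb R^d$ by $\alpha^Tc_S=\sum_\bi F_\bi(0)$, the sum being over the orderings of $S$. The de-biased lasso of order $J$ and its variance estimator are
\begin{equation}\label{eq:est}
\widehat b_J=\widetilde\xi+\sum_{1\le|S|\le J}c_Su_S,\qquad
\widehat V_J=n\sum_{1\le|S|\le J}c_Sc_S^Tw_S.
\end{equation}
Order 1 is \eqref{eq:ref} with a held-out initial estimate. Order 2 is
\[
\widehat b_2=\widehat b_1-\frac12\sum_{i\ne j}H_\emptyset^{-1}x_i\,\frac{b'''(a_i)}{b''(a_i)}\,\big(x_i^TH_{\{i\}}^{-1}x_j\big)\,u_iu_j.
\]

\section{Theoretical results}

In the following conditions, $K\ge1$ and $b$ do not depend on $n$.

\begin{assumption} $\|x\|_\infty\le K$ almost surely, and $\|x\|_{\psi_2}\le K$.\end{assumption}
\begin{assumption} The eigenvalues of $E(xx^T)$ lie in $[1/K,K]$.\end{assumption}
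\begin{assumption} Given $x$, the response has density $\exp\{-\rho_{\xi^0}(y,x)\}$ with respect to a fixed non-degenerate measure, whose cumulant function $b$ is finite on an open interval containing $[-K,K]$.\end{assumption}
\begin{assumption} $|x^T\xi^0|\le K$ almost surely.\end{assumption}
\begin{assumption} $P\{\lmin(X^TX/n)\ge1/K\}\ge1/K$.\end{assumption}

Assumptions 1--4 follow from the model and conditions of Xia et al.\ (2021). They also admit unbounded responses, as in Poisson regression. Assumption 5 forces $p<n$ and replaces the condition $p^2/n\to0$. By Lemma \ref{lem:design}, it is automatic when $p/n$ is below a constant depending on $K$. It also holds throughout $\limsup p/n<1$ when the covariates are linear transforms of independent variables.

The model may change arbitrarily with $n$, so the positive results hold uniformly over the models allowed by the assumptions.

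\begin{theorem}\label{thm:upper}
Suppose that Assumptions 1--5 hold, $J\ge1$ is fixed, $\ell=o(n)$, and
\begin{equation}\label{eq:new}
n\{s_0\log(p)/\ell\}^{J+1}\to0.
\end{equation}
Then \eqref{eq:est} is well defined with probability tending to one, and the following hold.
\begin{itemize}
\item[(i)] For fixed $m\ge1$ and non-random $A_n\in\mathbb R^{m\times d}$ of rank $m$,
\[
n^{1/2}(A_n\widehat V_JA_n^T)^{-1/2}A_n(\widehat b_J-\xi^0)\overset{\mathcal D}\longrightarrow N_m(0,I_m).
\]
\item[(ii)] For non-random unit vectors $\alpha_n$, we have $\alpha_n^T\widehat V_J\alpha_n=O_P(1)$.
\item[(iii)] If $p/n\to0$, then also $\alpha_n^T(\widehat V_J-\Theta_{\xi^0})\alpha_n=o_P(1)$.
\end{itemize}
\end{theorem}

\begin{remark}\normalfont
If $s_0\le n^{1-\epsilon}$, then \eqref{eq:new} holds with $\ell=\lceil n/\log n\rceil$ and $J+1>1/\epsilon$. Wald intervals for arbitrary, possibly dense, unit contrasts then have asymptotically nominal coverage and length $O_P(n^{-1/2})$. Under \eqref{eq:old}, part (iii) shows that the limiting variance is the one obtained by Xia et al.
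\end{remark}

No method can reach a larger range of sparsity.

\begin{theorem}\label{thm:lower}
For every $\kappa\in(0,1)$ there is a constant $K_\kappa$ with the following property. Let $K\ge K_\kappa$, $p/n\to\kappa$ and $1\le s_n\le p$. Let $\mathcal P_n$ be the set of logistic models that satisfy Assumptions 1--5 with $s_0\le s_n$. If $\log s_n/\log n\to1$, then for every $M>0$,
\[
\liminf_{n\to\infty}\ \inf_T\ \sup_{P\in\mathcal P_n}P\big(n^{1/2}|T-\beta_1^0|\ge M\big)\ge\frac12,
\]
where the infimum is over all estimators. Consequently, $\beta_1^0$ has an estimator that is root-$n$ consistent uniformly over $\mathcal P_n$ if and only if $\limsup_n\log s_n/\log n<1$.
\end{theorem}

The last result identifies when the corrections and the held-out sample can be dispensed with.

\begin{theorem}\label{thm:orig}
Suppose that Assumptions 1--5 hold and the response is bounded. If $s_0\log p=o(n^{1/2})$, then (i)--(iii) of Theorem \ref{thm:upper} hold for the original pair $(\widehat b,\widehat\Theta)$ in \eqref{eq:ref}. The statement is false with $O(n^{1/2})$ in place of $o(n^{1/2})$.
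\end{theorem}

\section{Concluding remarks}

Theorem \ref{thm:orig} justifies the procedure of Xia et al.\ at non-vanishing ratios $p/n$. Theorems \ref{thm:upper} and \ref{thm:lower} determine how far any modification of it can go under the same assumptions.

The lower bound is a worst case over covariate distributions, and its constant $K_\kappa$ grows as $\kappa\to0$. It says nothing about $p=o(n)$ or about Gaussian designs. When $p\asymp n$, we do not claim that $\widehat V_J$ is the smallest possible variance. Direct evaluation of \eqref{eq:est} takes $n^{J+O(1)}$ operations, and we have not studied finite-sample performance.

Several ingredients have precedents. Bias correction by sums over distinct observations underlies higher-order influence functions (Robins et al., 2008). A condition on the initial estimate of the form \eqref{eq:new} appears in Chang and Kuchibhotla (2026). Our order 2 term is a leave-out quadratic form in the sense of Kline et al.\ (2020). Liu and Li (2023) expand a same-sample inverse Gram matrix around a leave-out inverse, and Lemma \ref{lem:graph} is related to the graph bounds of Mingo and Speicher (2012). The lower bound uses Le Cam's method of mixtures. It borrows error reduction by majority gates from von Neumann (1956), and the use of successive blocks of coordinates from Kim and Roche (1998).

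\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}

Bai, Z. and Silverstein, J. (2010). \emph{Spectral Analysis of Large Dimensional Random Matrices}, 2nd ed. Springer.

Bai, Z. and Yin, Y. (1993). Limit of the smallest eigenvalue of a large dimensional sample covariance matrix. \emph{Ann. Probab.} 21.

Cai, T. and Guo, Z. (2017). Confidence intervals for high-dimensional linear regression: minimax rates and adaptivity. \emph{Ann. Statist.} 45.

Cai, T., Guo, Z. and Ma, R. (2023). Statistical inference for high-dimensional generalized linear models with binary outcomes. \emph{JASA} 118.

Chang, W. and Kuchibhotla, A. (2026). Sharp debiasing for smooth functional estimation in Banach spaces. arXiv:2604.01470.

Chen, X., Liu, L. and Mukherjee, R. (2024). Method-of-moments inference for GLMs and doubly robust functionals under proportional asymptotics. arXiv:2408.06103.

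Guo, Z., Rakshit, P., Herman, D. and Chen, J. (2021). Inference for the case probability in high-dimensional logistic regression. \emph{JMLR} 22.

Javanmard, A. and Montanari, A. (2014). Confidence intervals and hypothesis testing for high-dimensional regression. \emph{JMLR} 15.

Kim, J. H. and Roche, J. (1998). Covering cubes by random half cubes, with applications to binary neural networks. \emph{J. Comput. Syst. Sci.} 56.

Kline, P., Saggio, R. and S{\o}lvsten, M. (2020). Leave-out estimation of variance components. \emph{Econometrica} 88.

Liang, L. and Tan, Z. (2025). Debiased prediction inference with non-sparse loadings in misspecified high-dimensional regression models. arXiv:2507.10944.

Lin, L., Su, F., Mou, W., Ding, P. and Wainwright, M. (2024). When is it worthwhile to jackknife? Breaking the quadratic barrier for Z-estimators. arXiv:2411.02909.

Liu, L. and Li, C. (2023). New $\sqrt n$-consistent, numerically stable higher-order influence function estimators. arXiv:2302.08097.

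Liu, N., Li, C., Gu, Y. and Liu, L. (2026). Stabilized higher-order influence functions: statistical theory of a class of bilinear forms. arXiv:2607.04743.

Lu, J. (2026). Optimal linear functional estimation for proportionally high-dimensional linear models. arXiv:2610.06875.

Mingo, J. and Speicher, R. (2012). Sharp bounds for sums associated to graphs of matrices. \emph{J. Funct. Anal.} 262.

Robins, J., Li, L., Tchetgen Tchetgen, E. and van der Vaart, A. (2008). Higher order influence functions and minimax estimation of nonlinear functionals. \emph{IMS Collections} 2.

Sur, P. and Cand\`es, E. (2019). A modern maximum-likelihood theory for high-dimensional logistic regression. \emph{PNAS} 116.

van de Geer, S., B\"uhlmann, P., Ritov, Y. and Dezeure, R. (2014). On asymptotically optimal confidence regions and tests for high-dimensional models. \emph{Ann. Statist.} 42.

Vershynin, R. (2010). Introduction to the non-asymptotic analysis of random matrices. arXiv:1011.3027.

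von Neumann, J. (1956). Probabilistic logics and the synthesis of reliable organisms from unreliable components. In \emph{Automata Studies}. Princeton.

Xia, L., Nan, B. and Li, Y. (2021). De-biased lasso for generalized linear models with a diverging number of covariates. arXiv:2110.04433.

Zhang, C.-H. and Zhang, S. (2014). Confidence intervals for low dimensional parameters in high dimensional linear models. \emph{JRSS B} 76.
\par}

\appendix
\section{Technical proofs}

Constants $c,C>0$ do not depend on $n$ and may change from line to line. Inequalities are asserted for large $n$. Fix $\delta_0>0$ such that $b$ is finite near $[-K-\delta_0,K+\delta_0]$. On this interval $b''\ge c$ and each derivative of $b$ is bounded.

We use the following covariance bound (Vershynin, 2010, Theorem 5.39 and Remark 5.40). For $N$ i.i.d.\ vectors of bounded $\psi_2$-norm, restricted to a fixed subspace of dimension $k$, with probability at least $1-2e^{-t}$,
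\begin{equation}\label{eq:cov}
\Big\|N^{-1}\sum_ix_ix_i^T-E(xx^T)\Big\|\le C\max(\eta,\eta^2),\qquad\eta=\{(k+t)/N\}^{1/2}.
\end{equation}
In particular, if $d\le n$, then $\|X\|\le Cn^{1/2}$ with probability at least $1-2e^{-n}$.

\subsection{Lemmas}

Lemma \ref{lem:design} shows that Assumption 5 survives the removal of rows.

\begin{lemma}\label{lem:design}
Let Assumptions 1 and 2 hold.

(a) Under Assumption 5 there are $\gamma,c>0$ such that every fixed set $I$ of at least $(1-\gamma)n$ indices satisfies $P\{\lmin(\sum_{i\in I}x_ix_i^T)<cn\}\le e^{-cn}$.

(b) Assumption 5 holds, after enlarging $K$, if $p\le c_0(K)n$. It also holds if $\limsup p/n<1$ and $\widetilde x=\Gamma\zeta$, where $\Gamma$ is square and $\zeta$ has independent standardized coordinates.
\end{lemma}

\begin{proof}
Let $G$ be the Gram matrix of the first $N=\lceil(1-3\gamma)n\rceil$ rows. Let $M$ count its eigenvalues below $c_1n$. By interlacing, replacing a row changes $M$ by at most one. McDiarmid's inequality gives $P(|M-EM|\ge t)\le2e^{-2t^2/n}$.

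We first show that $EM=o(n)$ implies the conclusion of (a). For any fixed $\eta>0$, the span $\mathcal U$ of the corresponding eigenvectors has dimension at most $\eta n$, except with exponentially small probability. Let $X_2$ hold the next $\lfloor\gamma n\rfloor$ rows, and take $\eta$ small relative to $\gamma$. Apply \eqref{eq:cov} conditionally on $G$. Outside another exponentially small event, every $u=u_1+u_2$ with $u_1\in\mathcal U$ and $u_2\perp\mathcal U$ satisfies
\[
\|X_2u\|_2\ge cn^{1/2}\|u_1\|_2-Cn^{1/2}\|u_2\|_2,\qquad u^TGu\ge c_1n\|u_2\|_2^2.
\]
Together these give $G+X_2^TX_2\succeq cnI$. The rows are exchangeable, so the conclusion follows for any $I$.

For (a), take $c_1=1/(2K)$ and let $u$ be a unit eigenvector for $\lmin(G)$. Then $\lmin(X^TX)\le\lmin(G)+\sum_{i>N}(x_i^Tu)^2$. By Markov's inequality, $P(M=0)\ge1/K-6K^2\gamma\ge1/(2K)$ for small $\gamma$. Hence $EM=O(n^{1/2})$.

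The first case of (b) follows from \eqref{eq:cov}. In the second, choose $\gamma$ with $\limsup p/N<1$. The coordinates of $\zeta$ are uniformly sub-Gaussian. Along subsequences with $p/N\to r\in(0,1)$, the empirical spectral law of $N^{-1}\sum_{i\le N}\zeta_i\zeta_i^T$ converges to the Marchenko--Pastur law, whose support starts at $(1-r^{1/2})^2$ (Bai and Silverstein, 2010, Theorem 3.10). We have $\Gamma\Gamma^T\succeq I/K$, and the intercept adds at most one small eigenvalue. Thus $EM=o(n)$ for small $c_1$.
\end{proof}

Lemma \ref{lem:lasso} is the usual lasso bound, in the range of sparsity that we need.

\begin{lemma}\label{lem:lasso}
Let Assumptions 1--4 hold and $s_0\log(p)/\ell\to0$. With probability tending to one, \eqref{eq:lasso} has a minimizer, and every minimizer $\xi^0+u$ satisfies $\|u\|_2\le C\lambda s_0^{1/2}$ and $\|u\|_1\le C\lambda s_0$.
\end{lemma}

\begin{proof}
Let $P_\ell$ denote the sample average, and let $S$ be the support of $\xi^0$ together with the intercept. By Bernstein's inequality, the average score at $\xi^0$ has maximum norm at most $\lambda/2$ with probability tending to one. If the objective at $\xi^0+u$ is at most its value at $\xi^0$, then
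\[
0\le B(u):=P_\ell\{b(x^T\xi^0+x^Tu)-b(x^T\xi^0)-b'(x^T\xi^0)x^Tu\}\le\tfrac\lambda2(3\|u_S\|_1-\|u_{S^c}\|_1).
\]
Thus $\|u\|_1\le4|S|^{1/2}\|u\|_2$ and $B(u)\le\frac32\lambda|S|^{1/2}\|u\|_2$.

Choose a constant $T$ with $E\min\{(x^Te)^2,T^2\}\ge1/(2K)$ for all unit $e$. By symmetrization and contraction, the empirical version differs from this expectation by $O_P[\{s_0\log(p)/\ell\}^{1/2}]$, uniformly over $\|e\|_1\le4|S|^{1/2}$. The integrand of $B(u)$ is at least $c\min\{(x^Tu)^2,\delta_0^2\}$. Hence $B(u)\ge c\|u\|_2^2$ if $\|u\|_2\le\delta_0/T$.

For large $C$, the sublevel set therefore misses the sphere $\|u\|_2=C\lambda s_0^{1/2}$. It is convex and contains $0$, so it lies inside that sphere.
\end{proof}

Lemma \ref{lem:graph} is used for both the upper and the lower bound.

\begin{lemma}\label{lem:graph}
Consider a fixed loopless multigraph with $V$ vertices, $E_0$ edges and $k$ components. Attach to its vertices independent pairs $(\zeta_i,g_i)\in\mathbb R^d\times\mathbb R$ with $\|\zeta_i\|_{\psi_2}\le C$; constant vectors are allowed. Attach to each edge a non-random matrix with $\|M_e\|\le1$. Then
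\[
\Big|E\prod_{e=(i,j)}\zeta_i^TM_e\zeta_j\prod_ig_i\Big|\le C'd^{E_0-V+k}\prod_i\|g_i\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Fix a spanning forest. On each of the other $E_0-V+k$ edges, use the singular value decomposition to write $M_e$ as a sum of $d$ rank-one matrices of norm at most one. Each resulting term is a forest with extra factors $a^T\zeta_i$, $\|a\|_2\le1$, at its vertices.

At a leaf $i$, H\"older's inequality shows that the vector $E\{\zeta_ig_i\prod_a(a^T\zeta_i)\}$ has norm at most $C\|g_i\|_{L^2}$. Integrating out the leaf therefore creates one more linear factor at its neighbor, at the cost of $C\|g_i\|_{L^2}$. An isolated vertex has the same cost. Repeat until no vertex remains.
\end{proof}

For the next lemma and the proof of Theorem \ref{thm:upper}, we make three reductions. Each changes probabilities by $o(1)$.
\begin{enumerate}
\item We condition on $\widetilde\xi$ and assume $\|h\|_2\le\delta:=C\{s_0\log(p)/\ell\}^{1/2}$. By \eqref{eq:new}, $n\delta^{2J+2}\to0$.
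\item We condition each remaining row on $|x_i^Th|\le\delta_0$, which fails with probability at most $2e^{-c/\delta^2}$. The rows remain i.i.d.\ and sub-Gaussian. Now $c\le w_i\le C$ and $|m_i|\le C|x_i^Th|$, and each derivative of $\phi_i$ is bounded between $0$ and $x_i^Th$.
\item We replace $H_S^{-1}$ by $0$ when $\lmin(H_S)<cn$. By Lemma \ref{lem:design}, this has exponentially small probability, simultaneously over all $S$ of bounded size.
\end{enumerate}

\begin{lemma}\label{lem:moment}
Fix $q$. Let $\bi^1,\dots,\bi^q$ be non-empty tuples of length at most $J+1$, with union $U$. Join two tuples when they share an index, and let $k$ be the number of resulting components. For $z_r\in\{0,h\}$ and functions $g_i$,
\[
\Big|E\prod_{r\le q}F_{\bi^r}(z_r)\prod_{i\in U}g_i(x_i)\Big|\le Cn^{k-q-|U|}\prod_{i\in U}\|g_i(x_i)\|_{L^2}.
\]
Each factor may be formed with its own unit vector $\alpha$.
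\end{lemma}

There are $O(n^{|U|})$ choices of tuples with a given pattern of overlaps. After summation, a pattern thus contributes at most $Cn^{k-q}\prod_i\|g_i\|_{L^2}$.

\begin{proof}
By induction in \eqref{eq:rec}, $F_\bi(z)$ is a mixture, with non-random weights of bounded total mass, of products
\begin{equation}\label{eq:tree}
(\alpha^TH_\emptyset^{-1}x_{i_1})\prod_{l=2}^{|\bi|}\big(x_{i_{a(l)}}^TH_{\{i_1,\dots,i_{l-1}\}}^{-1}x_{i_l}\big)\prod_{l=1}^{|\bi|}\phi_{i_l}^{(e_l)}(t_lx_{i_l}^Tz).
\end{equation}
Here $1\le a(l)<l$, $e_l\le J$ and $t_l\in[0,1]$. The last product can be absorbed into the $g_i$. The other factors are bounded, and they form a tree in which $\alpha$ is a leaf.

Condition on the rows outside $U$. The event $\lmin(H_U)<cn$ contributes at most $Ce^{-cn}\prod_i\|g_i\|_{L^2}$. On its complement put $\zeta_i=n^{1/2}H_U^{-1/2}x_i$, treating the $q$ copies of $\alpha$ as further vertices, and let $\Gamma_{ij}=\zeta_i^T\zeta_j/n$. The $\zeta_i$ are independent with bounded $\psi_2$-norms. For $i\ne j$, every $L^r$ norm of $\Gamma_{ij}$ is $O(n^{-1/2})$.

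Consider a factor $x_a^TH_S^{-1}x_j$ of \eqref{eq:tree}, and let $R=U\setminus S$. Then $j\in R$ and $a\notin R$. With $W_R=\operatorname{diag}(w_i:i\in R)$, the Woodbury identity gives
\[
x_a^TH_S^{-1}x_j=w_j^{-1}\big[\Gamma_{aR}(W_R^{-1}+\Gamma_{RR})^{-1}\big]_j.
\]
Split $W_R^{-1}+\Gamma_{RR}=D+O$ into its diagonal and off-diagonal parts. Both $D^{-1}$ and $(D+O)^{-1}$ have bounded norm, and
\[
(D+O)^{-1}=\sum_{l<L}(-D^{-1}O)^lD^{-1}+(-D^{-1}O)^L(D+O)^{-1}.
\]
By H\"older's inequality, terms containing a remainder contribute at most $Cn^{-L/2}\prod_i\|g_i\|_{L^2}$. This suffices when $L=2(q+|U|)$.

In every other term, each factor is replaced by a product of off-diagonal entries of $\Gamma$ along a walk from $a$ to $j$, times bounded functions of single rows. We obtain a loopless multigraph with $|U|+q$ vertices, $k'\le k$ components and some number $E_0$ of edges. Lemma \ref{lem:graph} bounds its expectation by $Cn^{-E_0}n^{E_0-|U|-q+k'}\prod_i\|g_i\|_{L^2}$.
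\end{proof}

\subsection{Proof of Theorem \ref{thm:upper}}

Let $\|\alpha\|_2=1$ and $\varepsilon_i=y_i-b'(x_i^T\xi^0)$, so that $u_i=m_i+\varepsilon_i$. Given $X$, the $\varepsilon_i$ are independent and centered, with bounded moments of each order. By \eqref{eq:exact}, with probability tending to one, $\alpha^T(\widehat b_J-\xi^0)=Z+R_1-R_2$, where
\[
Z=\sum_{1\le|\bi|\le J}F_\bi(0)\varepsilon_\bi,\qquad
R_1=\sum_{1\le|\bi|\le J}F_\bi(0)(u_\bi-m_\bi-\varepsilon_\bi),\qquad
R_2=\sum_{|\bi|=J+1}F_\bi(h)m_\bi.
\]

\emph{Remainders.} We have $\|m_i\|_{L^4}\le C\delta$. Lemma \ref{lem:moment} with $q=2$ and $k\le2$ gives $ER_2^2\le C\delta^{2J+2}=o(1/n)$.

Each monomial in $R_1$ contains at least one $\varepsilon$ and at least one $m$. Disjoint tuples therefore contribute zero to $E(R_1^2\mid X)$. The lemma with $q=2$ and $k=1$ gives $ER_1^2\le C\delta^2/n=o(1/n)$.

\emph{Cumulants.} Let $\mathcal K_q$ be the $q$th cumulant of $n^{1/2}Z$ given $X$, and expand it multilinearly. The conditional joint cumulant of $\varepsilon_{\bi^1},\dots,\varepsilon_{\bi^q}$ vanishes unless the tuples form one component. In that case it is a finite sum of products of bounded functions of single rows. Thus $\mathcal K_q^2$ involves $2q$ tuples with at most two components, and
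\begin{equation}\label{eq:cum}
E\mathcal K_q^2\le Cn^q\,n^{2-2q}=Cn^{2-q}.
\end{equation}
So $\mathcal K_1=0$, $\mathcal K_2=O_P(1)$, and $\mathcal K_q=o_P(1)$ for $q\ge3$. The same bounds hold for joint cumulants formed with several unit vectors.

\emph{Variance.} We have $\mathcal K_2=n\sum_S(\alpha^Tc_S)^2\prod_{i\in S}b''(x_i^T\xi^0)$. Telescope its difference from $\alpha^T\widehat V_J\alpha$. Each term gains a factor $b''(x_i^T\xi^0)-w_i$, which is at most $C|x_i^Th|$ in absolute value. The argument for \eqref{eq:cum} then gives $E(\mathcal K_2-\alpha^T\widehat V_J\alpha)^2\le C\delta^2$. This proves (ii). The singletons in \eqref{eq:est} show that $\widehat V_J\succeq nH_\emptyset^{-1}\succeq cI$ with probability tending to one.

\emph{Part (i).} Write $A_n=T_nA_n^0$, where $A_n^0$ has orthonormal rows. The matrix $G_n=(A_n\widehat V_JA_n^T)^{-1/2}T_n$ is a function of $X$, and it satisfies $G_nA_n^0\widehat V_JA_n^{0T}G_n^T=I_m$. Hence $\|G_n\|=O_P(1)$.

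Up to $o_P(1)$, the statistic in (i) is therefore a vector with conditional mean zero, conditional covariance $I_m+o_P(1)$, and higher conditional cumulants $o_P(1)$. Every subsequence has a further subsequence along which all these limits hold almost surely. The method of moments gives conditional convergence to $N_m(0,I_m)$, and bounded convergence gives (i).

\emph{Part (iii).} The Sherman--Morrison formula gives $|\alpha^TH_\emptyset^{-1}x_j|\le|\alpha^TH_{\{j\}}^{-1}x_j|$ outside an exponentially small event. So the first factor in \eqref{eq:tree} has $L^r$ norms $O(1/n)$. In each later factor $x_a^TH_S^{-1}x_j$, the row $x_a$ is independent of $H_S^{-1}x_j$, so the $L^r$ norms are $O(d^{1/2}/n)$.

Sets of size $k$ thus contribute $O_P\{(d/n)^{k-1}\}$ to $\alpha^T\widehat V_J\alpha$. When $p/n\to0$, only $n\alpha^TH_\emptyset^{-1}\alpha$ remains. Finally, $\|H_\emptyset/n-\Theta_{\xi^0}^{-1}\|=o_P(1)$ by \eqref{eq:cov}, $\delta\to0$ and $\ell=o(n)$. \qed

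\subsection{Proof of Theorem \ref{thm:lower}}

The final equivalence follows from the displayed bound, applied along a subsequence, and from Remark 1. It remains to prove the bound.

Call the covariate of interest $a$ and the other covariates $z$. Tilting a logistic model by $\exp[ta\{y-f_*(z)\}]$ shifts the coefficient of $a$ by $t$, whatever the function $f_*$. We construct a prior on the model and on $f_*$ under which the posterior mean of $f_*$ almost interpolates the observed responses. The tilt is then almost invisible.

Fix $M$ and an integer $L$. Under the reference law $P_0$, let $z$ be uniform on $\{\pm1\}^{p-2}$, and let $y\sim\mathrm{Bernoulli}(\pi)$ be independent of $z$. Here $\pi=c_*\kappa^2$ for a small absolute constant $c_*$. Let $Z$ and $Y$ collect $n$ observations. Choose disjoint blocks of $p_l=\lfloor2^{-l-1}\kappa n\rfloor$ columns, $l=1,\dots,L$. With $Z_l$ the $l$th block, put $B_l=Z_lZ_l^T/p_l$, which has unit diagonal. Define
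\[
\maj(g,g',g'')=gg'+gg''+g'g''-2gg'g'',
\]
acting entrywise on vectors. This function is affine in each argument.

\medskip\noindent\textbf{Step 1: a polynomial that almost interpolates $Y$.}
Put $f^0=0$ and
\[
g^l=f^{l-1}+B_l(Y-f^{l-1}),\qquad f^l=\maj(g^l,g^l,g^l),\qquad e_l=\|Y-f^l\|_2^2/n.
\]
Then $g^l-Y=(B_l-I)(Y-f^{l-1})$. Under $P_0$, condition on $Y$, the earlier blocks and row $i$. The $i$th entry of $g^l-Y$ is then a Rademacher sum with variance at most $\sigma_l^2=ne_{l-1}/p_l$. For $y\in\{0,1\}$ we have $|3g^2-2g^3-y|\le3|g-y|^2+2|g-y|^3$. Hence, if $\sigma_l\le1$, the conditional mean of $e_l$ is at most $C\sigma_l^4$, with $C$ absolute.

If $e_{l-1}\le2\pi8^{-(l-1)}$, then $\sigma_l^2\le64\pi4^{-l}/\kappa\le1$. By Markov's inequality, $e_l>2\pi8^{-l}$ then has conditional probability at most $Cc_*2^{-l}$. Also $e_0\le2\pi$ with probability tending to one. For small $c_*$ we conclude that
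\begin{equation}\label{eq:half}
P_0(e_L\le8^{-L})\ge1/2.
\end{equation}

We next record an expansion. Consider a vector built from functions of single observations by a fixed number of sums, entrywise products and multiplications by the $B_l$. Any power of its $i$th entry is a finite combination of sums over labelings of trees whose root is labeled $i$. Edges carry entries of the $B_l$. Identify equal labels and delete loops, which carry the value 1. By Lemma \ref{lem:graph}, a connected term with $V$ distinct labels and vertex functions $g_j$ has $P_0$-expectation bounded in absolute value by
\begin{equation}\label{eq:conn}
Cn^{1-V}\prod_j\|g_j\|_{L^2}.
\end{equation}
There are $O(n^{V-1})$ such terms with root $i$.

In $\operatorname{Var}_0(e_L)$, terms with disjoint labels are independent, and overlapping terms form a connected graph. So \eqref{eq:conn} gives $\operatorname{Var}_0(e_L)=O(1/n)$, and \eqref{eq:half} gives $E_0e_L\le8^{-L}+o(1)$.

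Now let the observations be i.i.d.\ with density $1+\psi$ relative to $P_0$, where $\|\psi\|_{L^2}=o(1)$. Multiply each vertex function by $1+\psi$ and expand. Then \eqref{eq:conn} yields two facts:
\begin{itemize}
\item[(F1)] $Ee_L\le8^{-L}+o(1)$.
\item[(F2)] If the functions of single observations are bounded by $R\ge1$, each entry of such a vector has $L^q$ norm at most $C_qR^C$. The exponent does not depend on $q$.
\end{itemize}

\noindent\textbf{Step 2: the prior.}
Take three complete ternary trees with leaves at level 1 and roots at level $L$. Number all their nodes $v=1,\dots,N$ in order of increasing level $l(v)$. Define scales
\[
D_0=n^\epsilon,\qquad D_v=D_{v-1}^{\varrho}\quad(1\le v\le N+1).
\]
Below, a $C$ in the exponent of a scale depends only on $L$, and finitely many such exponents occur. Choose $\varrho\ge8$ so large that always $D_{v-1}^C\le D_v^{1/2}$. Then choose $\epsilon>0$ so that $D_{N+1}\le n^{1/10}$. Multiplicative constants are absorbed into powers of $D_0$.

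Let $\omega=1/D_0$ and $\lambda_v=n^{-1/2}/D_v$. Node $v$ carries a vector $\theta_v$ supported on block $l(v)$. Under a base law $\mu$ for $\tau=(\theta_1,\dots,\theta_N)$, all these coordinates are independent. Each equals $\pm\lambda_v$ with probability $\omega/2$ for each sign, and 0 otherwise. Put $\theta_v^*=\theta_v/(\omega\lambda_v^2p_{l(v)})$. Then
\begin{equation}\label{eq:sizes}
\|\theta_v\|_2\le1/D_v,\qquad\|\theta_v^*\|_\infty\le CD_0D_vn^{-1/2}.
\end{equation}

Let $\chi_v(z)$ be $z^T\theta_v^*$ truncated to $[-D_v^2,D_v^2]$. Node $v$ has input $f_v$ and output $f_v+\chi_v$. The input is 0 at a leaf. At any other node it is $\maj$ of the outputs of the three children. Let $f_*$ be $\maj$ of the outputs of the three roots. Then $f_v$ depends only on $\theta_{<v}$, and $|f_v|\le D_{v-1}^C$ and $|f_*|\le D_N^C$. Flipping one coordinate of $z$ changes $f_v$ by at most $D_{v-1}^Cn^{-1/2}$.

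Define
\[
\Psi_\tau(z,y)=\exp\Big[\sum_v(z^T\theta_v)\{y-f_v(z)\}\Big],\qquad c_\tau=E_0\Psi_\tau,\qquad dP_\tau=c_\tau^{-1}\Psi_\tau\,dP_0.
\]
Under $P_\tau$, the log-odds of $y$ given $z$ equal $\logit\pi+z^T\sum_v\theta_v$. We give $\tau$ the prior proportional to $c_\tau^n\,\mu(d\tau)$.

Let $S_\tau(z)=\sum_vD_v^{1/2}|z^T\theta_v|$. Then $|\log\Psi_\tau|\le S_\tau$, and $\|S_\tau\|_{\psi_2}\le D_0^{-2}$ under $P_0$. Thus, uniformly in $\tau$,
\begin{equation}\label{eq:close}
|\log c_\tau|\le CD_0^{-2},\qquad\|dP_\tau/dP_0-1\|_{L^2}\to0.
\end{equation}
Under $\mu$, Chernoff's bound shows that $\tau$ has more than $6Nn/D_0$ non-zero entries with probability at most $2^{-6Nn/D_0}$. The prior has $\mu$-density at most $\exp(Cn/D_0^2)$. Since $s_n=n^{1-o(1)}$, the vector $\sum_v\theta_v$ has at most $s_n-2$ non-zero entries with prior probability tending to one.

\medskip\noindent\textbf{Step 3: intermediate circuits and a typical event.}
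For $0\le k\le N$, let \emph{circuit $k$} evaluate the same trees on vectors in $\mathbb R^n$. A node $v\le k$ adds $\chi_v(Z)$ to its input. A node $v>k$ maps its input $f$ to $f+B_{l(v)}(Y-f)$. Let $O_k$ be $\maj$ of the root outputs. It depends on $\tau$ only through $\theta_{\le k}$, and
\[
O_0=f^L,\qquad O_N=f_*(Z).
\]
Put $r_v=Y-f_v(Z)$. Circuits $v$ and $v-1$ differ only at node $v$, and each operation on the path from $v$ to the output is affine. Therefore
\begin{equation}\label{eq:affine}
O_v=O_{v-1}+\mathcal J_v\{\chi_v(Z)-B_{l(v)}r_v\}.
\end{equation}
Here $\mathcal J_v$ depends only on the data and $\theta_{<v}$. It is a product of at most $2L$ matrices of the forms $I-B_l$ and $\operatorname{diag}(g'+g''-2g'g'')$, where $g',g''$ are node outputs in circuit $v-1$.

Let $\mathcal G$ be the event that, for all $v$ and $k$:
\begin{itemize}
\item[(a)] $\|Z\|\le Cn^{1/2}$;
\item[(b)] $\chi_v(Z)=Z\theta_v^*$;
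\item[(c)] all vectors in circuit $k$ have maximum norm at most $D_k^C$;
\item[(d)] $\|Z^Tr_v\|_\infty\le n^{1/2}D_{v-1}^C$.
\end{itemize}
On $\mathcal G$ we have $\|\mathcal J_v\|\le D_{v-1}^C$. We claim that $P_\tau^n(\mathcal G)\to1$ uniformly in $\tau$.

Under $P_0^n$, (a) fails with probability at most $2e^{-n}$. The likelihood ratio has $L^2$ norm $e^{o(n)}$ by \eqref{eq:close}, so (a) follows from the Cauchy--Schwarz inequality. For (b), apply Hoeffding's inequality with \eqref{eq:sizes} to each row, and transfer the bound row by row in the same way. For (c), use (F2) with $q>2/\epsilon$, Markov's inequality and a union bound.

For (d), let $z'$ be $z$ with coordinate $j$ flipped. This flip changes $\log\Psi_\tau$ by at most $\{1+S_\tau(z)\}n^{-1/2}\le1$. With $r(z)=y-f_v(z)$, symmetry of $P_0$ gives
\[
|E_\tau z_jr(z)|=\tfrac12\Big|E_\tau z_j\Big\{r(z)-r(z')\frac{\Psi_\tau(z',y)}{\Psi_\tau(z,y)}\Big\}\Big|\le D_{v-1}^Cn^{-1/2}.
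\]
Hoeffding's inequality over the observations and a union bound over $j$ now give (d).

\medskip\noindent\textbf{Step 4: the overlap of two posterior draws.}
Fix data satisfying (a). By the choice of prior, the posterior is
\[
\Pi(d\tau)\propto\exp\Big(\sum_v\theta_v^TZ^Tr_v\Big)\mu(d\tau).
\]
Given $\theta_{<v}$, let $\nu_v$ be the base law of $\theta_v$ tilted by $\exp(\theta_v^TZ^Tr_v)$. It has independent coordinates. Its normalizing constant $\mathcal N_v(\theta_{<v})$ satisfies, by Jensen's inequality and Hoeffding's lemma,
\[
1\le\mathcal N_v\le\exp(\lambda_v^2\|Z^Tr_v\|_2^2/2)\le\exp(n/D_v).
\]
We have $\Pi\propto\prod_v\nu_v\mathcal N_v$. So the posterior law of $\theta_v$ given $\theta_{<v}$ has $\nu_v$-density proportional to an average of $\prod_{u>v}\mathcal N_u$. This density is at most $\exp(Nn/D_{v+1})$.

Let $\bar\theta_v=E_{\nu_v}\theta_v^*$. For a vector $G$ that is fixed given $\theta_{<v}$ and has $\|G\|_2\le D_v^C$, Hoeffding's inequality and \eqref{eq:sizes} give
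\begin{equation}\label{eq:post}
\Pi\{|G^T(\theta_v^*-\bar\theta_v)|>1/D_0\mid\theta_{<v}\}\le2\exp\Big(-\frac n{D_v^C}+\frac{Nn}{D_{v+1}}\Big)\le\exp(-n^{0.9}).
\end{equation}

For $j$ in block $l(v)$, put $t_j=\lambda_v(Z^Tr_v)_j$. Under (d), $|t_j|\le D_{v-1}^C/D_v\le1$, and
\[
\bar\theta_{vj}=\frac{\sinh t_j}{\lambda_vp_{l(v)}(1-\omega+\omega\cosh t_j)}=\frac{(Z^Tr_v)_j}{p_{l(v)}}\{1+O(t_j^2)\}.
\]
Define $\bar O_v=O_{v-1}+\mathcal J_v(Z\bar\theta_v-B_{l(v)}r_v)$, which is a function of $\theta_{<v}$. On $\mathcal G$, the last display and \eqref{eq:affine} give
\begin{equation}\label{eq:steps}
\|\bar O_v-O_{v-1}\|_2\le n^{1/2}D_{v-1}^C/D_v^2,\qquad O_v-\bar O_v=\mathcal J_vZ(\theta_v^*-\bar\theta_v).
\end{equation}

Take independent posterior draws $\tau,\tau'$, and mark quantities belonging to $\tau'$ by primes. Put
\[
Q_v=(Y-O_v)^T(Y-O_v')/n,\qquad\bar Q_v=(Y-\bar O_v)^T(Y-\bar O_v')/n.
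\]
On $\mathcal G\cap\mathcal G'$, \eqref{eq:steps} and (c) give $|\bar Q_v-Q_{v-1}|\le1/D_0$. They also give
\[
\bar Q_v-Q_v=G_1^T(\theta_v^*-\bar\theta_v)+G_2^T(\theta_v^{*\prime}-\bar\theta_v'),
\]
where $G_1=Z^T\mathcal J_v^T(Y-O_v')/n$ and $G_2=Z^T\mathcal J_v^{\prime T}(Y-\bar O_v)/n$ have norms at most $D_v^C$. The vector $G_1$ is a function of $(\theta_{<v},\tau')$, and $G_2$ is a function of $(\tau,\theta'_{<v})$. So \eqref{eq:post} applies to each, on the event that its norm bound holds. Summing over $v$ and using $Q_0=e_L$, we obtain
\begin{equation}\label{eq:overlap}
\Pi^{\otimes2}\big(\mathcal G\cap\mathcal G'\cap\{|Q_N-e_L|>3N/D_0\}\big)\le2N\exp(-n^{0.9}).
\end{equation}

\noindent\textbf{Step 5: two indistinguishable mixtures.}
Let $t_*=2Mn^{-1/2}$, so that $t_*|y-f_*(z)|\le n^{-0.4}$. For $t\in\{0,t_*\}$ and $a\in\{\pm1\}$, define
\[
\widetilde P_{\tau,t}(a,z,y)=\tfrac12[1+ta\{y-f_*(z)\}]P_\tau(z,y).
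\]
Mix the $n$-fold products over the prior. The two mixtures give $(Z,Y)$ the same law. Given $(Z,Y)$, their likelihood ratio is
\[
\Lambda=\int\prod_i[1+t_*a_i\{y_i-f_*(z_i)\}]\,\Pi(d\tau).
\]
Let $\Lambda_{\mathcal G}$ be the same integral over $\mathcal G$, and let $E_a$ average over uniform signs. Then $E_a\Lambda_{\mathcal G}=\Pi(\mathcal G)$. Using $1+x\le e^x$, the bound $|Q_N|\le n^{0.1}$ and \eqref{eq:overlap},
\[
E_a\Lambda_{\mathcal G}^2\le\int_{\mathcal G\cap\mathcal G'}e^{4M^2Q_N}\,d\Pi^{\otimes2}\le\exp\{4M^2(e_L+3N/D_0)\}+o(1).
\]
Also,
\[
E_a|\Lambda-1|\le1-\Pi(\mathcal G)+\{E_a\Lambda_{\mathcal G}^2-2\Pi(\mathcal G)+1\}^{1/2}.
\]
By Step 3, $\Pi(\mathcal G)\to1$ in probability. By (F1), $e_L\le2^{-L}$ with probability at least $1-4^{-L}-o(1)$. The total variation distance between the mixtures is therefore at most
\begin{equation}\label{eq:tv}
4^{-L}+\{\exp(4M^22^{-L})-1\}^{1/2}+o(1).
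\end{equation}

\noindent\textbf{Step 6: membership in $\mathcal P_n$.}
Define
\[
P_{\tau,t}(a,z,y)\propto1\{S_\tau(z)\le1/D_0\}\,\exp[ta\{y-f_*(z)\}]\,P_\tau(z,y).
\]
Without the indicator, its density relative to $\widetilde P_{\tau,t}$ is $1+O(n^{-0.8})$, so the squared Hellinger distance is $o(1/n)$. The indicator removes mass at most $C\exp(-cD_0^2)$. Hence the $n$-fold products differ by $o(1)$ in total variation, uniformly in $\tau$. Under $P_{\tau,t}$, the log-odds of $y$ are exactly $ta+\logit\pi+z^T\sum_v\theta_v$.

To make the covariates centered, as Xia et al.\ take them to be, draw an independent uniform sign $\varsigma$. Report $\widetilde x=\varsigma(a,1,z^T)^T$, with response $y$ if $\varsigma=1$ and $1-y$ otherwise. This cannot increase total variation distances. The result is a logistic model with $p$ covariates and $\beta_1^0=t$. Its linear predictor is bounded by $|\logit\pi|+1$.

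The law of $\widetilde x$ is supported on a subset of $\{\pm1\}^p$ of uniform measure $1-o(1/n)$. On that subset its density is $1+o(1)$, uniformly. Assumptions 1 and 2 follow with absolute constants. Moreover, the sample can be coupled to contain $(1-o(1))n$ independent uniform rows with probability tending to one. Multiplying these rows, intercept included, by independent signs gives a matrix of i.i.d.\ signs with the same Gram matrix. The smallest eigenvalue of that Gram matrix, divided by $n$, tends to $(1-\kappa^{1/2})^2$ (Bai and Yin, 1993). Thus Assumptions 1--5 hold with a constant $K_\kappa$ that does not depend on $L$ or $M$.

Finally, condition the prior on the sparsity event of Step 2, at a cost of $o(1)$. We have two mixtures over $\mathcal P_n$, with $\beta_1^0=0$ and $\beta_1^0=2Mn^{-1/2}$, whose distance is at most \eqref{eq:tv}. For any $T$, the two probabilities of an error of at least $Mn^{-1/2}$ sum to at least one minus this distance. Let $n\to\infty$ and then $L\to\infty$. \qed

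\subsection{Proof of Theorem \ref{thm:orig}}

Put $g=\widehat\xi-\xi^0$, $W(z)=\operatorname{diag}[b''\{x_i^T(\xi^0+z)\}]$ and $v(z)=n^{1/2}X\{X^TW(z)X\}^{-1}\alpha$, where $\|\alpha\|_2=1$. We work on the events of Lemmas \ref{lem:design} and \ref{lem:lasso}, with $\|X\|\le Cn^{1/2}$. Then $\|Xg\|_\infty\le Cs_0\lambda\to0$. Taylor's theorem gives
\[
n^{1/2}\alpha^T(\widehat b-\xi^0)=v(g)^T(\varepsilon+r),\qquad|r_i|\le C(x_i^Tg)^2.
\]

\emph{The estimated weights.} The function $b$ is holomorphic near $[-K,K]$. On a complex $\ell_1$-ball of some fixed radius $r_0$, we therefore have $|W_{ii}(z)/W_{ii}(0)-1|\le1/2$. On that ball $v$ is holomorphic and $\|v(z)\|_2\le C$. Cauchy's estimate and polarization give
\[
v(z)-v(0)=\sum_{k\ge1}\sum_{j_1,\dots,j_k}z_{j_1}\cdots z_{j_k}v_{j_1\dots j_k},\qquad\|v_{j_1\dots j_k}\|_2\le C(e/r_0)^k.
\]
The coefficients are real and depend only on $X$. Since the $\varepsilon_i$ are bounded, the sub-Gaussian maximal inequality yields
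\[
E\Big[\sup_{\|z\|_1\le Cs_0\lambda}|\{v(z)-v(0)\}^T\varepsilon|\ \Big|\ X\Big]\le C\sum_{k\ge1}(Cs_0\lambda)^k(k\log p)^{1/2}\le\frac{Cs_0\log p}{n^{1/2}}\to0.
\]

\emph{The quadratic remainder.} Sort the coordinates of $g$ by size and split them into groups of $s_0$. This shows that $\|Xg\|_4\le C\lambda s_0^{1/2}\sup_u\|Xu\|_4$, where $u$ ranges over $s_0$-sparse unit vectors. The supremum is at most twice the maximum over a net with at most $(5d)^{s_0}$ points.

For fixed $u$, the $k$th largest $|x_i^Tu|$ exceeds $t$ with probability at most $(2en/k)^ke^{-ckt^2}$. Take $t^2=C\{\log(en/k)+s_0\log(p)/k\}$, and sum over $k$ and over the net. With probability tending to one,
\[
\sup_u\|Xu\|_4^4\le C(n+s_0^2\log^2p)\le Cn.
\]
Thus $|v(g)^Tr|\le C\|Xg\|_4^2\le Cn^{1/2}s_0\lambda^2\to0$.

\emph{The leading term.} Let $H^0=X^TW(0)X$, and let $H^0_{-i}$ omit row $i$. Then $|v_i(0)|\le n^{1/2}|x_i^T(H^0_{-i})^{-1}\alpha|$. By Lemma \ref{lem:design} and a union bound, $\|v(0)\|_\infty=O_P[\{\log(n)/n\}^{1/2}]$.

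The conditional variance of $v(0)^T\varepsilon$ is $n\alpha^T(H^0)^{-1}\alpha\in[c,C]$. Also $\|\widehat\Theta-n(H^0)^{-1}\|=o_P(1)$, because $W_{ii}(g)/W_{ii}(0)\to1$ uniformly. Lyapunov's theorem given $X$, with the standardization used for Theorem \ref{thm:upper}, proves (i) and (ii). Part (iii) follows from \eqref{eq:cov}.

\emph{Sharpness.} Take a logistic model with $p=\lceil n^{1/2}/\log n\rceil$ independent uniform sign covariates, intercept 1, and all slopes equal to $\lambda$. Then $p\lambda\to0$, the assumptions hold, and $s_0\log p\asymp n^{1/2}$.

Since $|E(x_jy)|\le\lambda/4$, Hoeffding's inequality gives $\max_{j\ge1}|n^{-1}\sum_ix_{ij}(y_i-\bar y)|<\lambda$ with probability tending to one. The lasso is then $(\logit\bar y,0,\dots,0)$. The Newton step is the least squares fit of $(y_i-\bar y)/\{\bar y(1-\bar y)\}$ on $x_i$. Its slopes have norm $O_P(p^{1/2}\lambda)$, and the covariate means have norm $O_P\{(p/n)^{1/2}\}$. Its intercept is therefore $O_P(p\lambda n^{-1/2})=o_P(n^{-1/2})$.

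On the other hand, $Ey=b'(1)+\frac12b'''(1)p\lambda^2\{1+o(1)\}$ and $n^{1/2}p\lambda^2\to c_\lambda^2/2$. By the delta method, $n^{1/2}$ times the error in the intercept of $\widehat b$ converges to a normal law with mean $c_\lambda^2b'''(1)/\{4b''(1)\}\ne0$. Its estimated variance converges to $1/b''(1)$, so (i) fails. \qed

\end{document}
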